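\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand\Sc{\mathcal{S}}
\newcommand\Zb{\mathbb{Z}}
\newcommand\Rb{\mathbb{R}}
\newcommand\Ph{\widehat{P}}
\newcommand\Bc{\mathcal{B}}
\newcommand\Qc{\mathcal{Q}}

\begin{document}

\title{{\Large\bf Asymptotic enumeration of walks in the quarter plane\\ with arbitrary steps and arbitrary boundary behavior}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the asymptotic number of excursions of walks in the quarter plane with bounded steps, nonnegative weights and arbitrary rules along the two axes, under irreducibility and periodicity assumptions. There are three regimes, according to whether the corner, an axis or the interior governs the growth. In the last one we prove a counterpart of the Denisov--Wachtel theorem for obliquely reflected walks, with an exponent that can depend on the boundary steps. It gives the exact asymptotics of the return time of reflected random walks with zero drift. The growth constant is algebraic unless the growth is purely exponential, in which case it can be transcendental.
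\end{abstract}

\noindent {\it AMS Subject Classification}: 05A16, 05A15, 60J10, 60F05

\section{Introduction}

The asymptotic enumeration of excursions in the quarter plane $\Zb_+^2$ is well understood when the axes merely forbid steps. For steps not contained in a half-plane, Denisov and Wachtel \cite{DW} showed that the number of excursions of length $n$ behaves as $C\rho^{-n}n^{-1-\pi/\xi}$, with explicit $\rho$ and $\xi$. Bostan, Raschel and Salvy \cite{BRS} deduced nonholonomy from this.

Far less is known when the walk obeys other rules along the axes, as it does in most queueing models. Adan, van Leeuwaarden and Raschel \cite{ALR} solved one such counting problem by the compensation approach. They found a purely exponential growth, governed by a zero of an infinite series whose arithmetic nature they left open, and they asked how far their restrictions on the steps can be removed. Two questions arise:
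\begin{enumerate}
\item Which asymptotic behaviors can arbitrary steps and boundary rules produce?
\item What follows for the nature of the growth constant and of the generating function?
\end{enumerate}

Particular small-step models with boundary weights are studied in \cite{BOR,Bo}, and general results on systems with one catalytic variable are in \cite{BD}. For reflected \emph{random} walks, exponential rates have been described by large deviations \cite{IR}. The delicate case is that of zero drift in the interior. There the recurrence classification is in \cite{FMM}, and Aspandiiarov, Iasnogorodski and Menshikov \cite{AIM} found the threshold for the moments of the return time. Da Costa, Menshikov and Wade \cite{CMW} allowed thick boundaries and proved power-law bounds on its tail. To our knowledge, exact asymptotics have not been obtained for general bounded steps.

Let us describe the model. Fix $L\geq1$ and weights $P(x,y)\geq0$ for $x,y\in\Zb_+^2$. We require that $P(x,y)=0$ if $|x-y|_\infty>L$, and that $P(x,x+s)$ depend on $x$ only through $(\min(x_1,L),\min(x_2,L))$. For $x_1,x_2\geq L$ write $P(x,x+s)=w(s)$. Let $\Sc$ be the support of $w$ and put
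\[
\chi(\theta)=\sum_s w(s)e^{\theta\cdot s},\qquad \theta\in\Rb^2 .
\]
Forgetting boundaries gives three simpler kernels: the free kernel $P_0$ on $\Zb^2$, the kernel $P_1$ on $\Zb\times\Zb_+$ that keeps only the horizontal boundary, and the kernel $P_2$ on $\Zb_+\times\Zb$ that keeps only the vertical one. Throughout we assume:
\begin{center}
\emph{$P$, $P_1$ and $P_2$ are irreducible, and $\Sc$ spans $\Rb^2$.}
\end{center}
The set $\Sc$ may lie in a half-plane, as it does in \cite{ALR}. With $o=(0,0)$, let
\[
q_n=P^n(o,o),\qquad Q(z)=\sum_{n\geq0}q_nz^n .
\]
Denote by $p$ the period of $P$ and by $\rho$ the radius of convergence of $Q$. Let $\rho_1,\rho_2$ be the corresponding radii for $P_1,P_2$, and let $\rho_0=1/\inf\chi$. We shall see that $\rho\leq\rho_i\leq\rho_0$ for $i=1,2$.

When $\rho=\rho_0$, the function $\chi$ has a unique minimum $\theta^*$. We then replace $P(x,y)$ by $\rho P(x,y)e^{\theta^*\cdot(y-x)}$, so that $w$ becomes a centered probability. Let $\Sigma$ be its covariance matrix, and put
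\[
\xi=\arccos\big(-\Sigma_{12}/\sqrt{\Sigma_{11}\Sigma_{22}}\big),\qquad T(j,j')=\sum_kP_1\big((0,j),(k,j')\big).
\]
Call the horizontal boundary \emph{reflecting} if $\sum_nT^n(0,0)=\infty$, and \emph{absorbing} otherwise. In the reflecting case there are positive solutions of $Th=h$ and $h^*T=h^*$ that tend to $1$ at infinity (Lemma \ref{layer}). We define
\begin{equation}\label{angle}
m=\sum_{j\geq0}h^*(j)\sum_sP_1\big((0,j),(0,j)+s\big)\,h(j+s_2)\,s,\qquad
\beta_1=\arctan\frac{\Sigma_{12}-2m_1}{\sqrt{\det\Sigma}} .
\end{equation}
The type of the vertical boundary and its angle $\beta_2$ are defined symmetrically. Finally, let
\begin{equation}\label{kappa}
\kappa=\begin{cases}\pi/\xi&\text{if both boundaries are absorbing,}\\ \pi/(2\xi)&\text{if exactly one is,}\\ |\beta_1+\beta_2|/(2\xi)&\text{if both are reflecting.}\end{cases}
\end{equation}

\begin{thm}\label{main}
There is a constant $C>0$ such that the following holds as $n\to\infty$ along the multiples of $p$.
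\begin{enumerate}[label={\rm(\roman*)}]
\item If $\rho<\min(\rho_1,\rho_2)$, then $\rho^nq_n\to C$.
\item Let $\rho=\min(\rho_1,\rho_2)<\rho_0$, and assume that $P_i$ has period $p$ whenever $\rho_i=\rho$. Then $\rho^nq_n\sim Cn^{-3/2}$ if $Q(\rho)<\infty$, and $\rho^nq_n\sim Cn^{-1/2}$ if $Q(\rho)=\infty$.
\item Let $\rho=\rho_0$, and assume that $\Sc$ generates $\Zb^2$ and that $P_0$ has period $p$. Then
\[
\rho^nq_n\sim C\times\begin{cases}
n^{-1-\kappa}&\text{if }Q(\rho)<\infty,\ \kappa>0,\\
n^{-1}(\log n)^{-2}&\text{if }Q(\rho)<\infty,\ \kappa=0,\\
n^{\kappa-1}&\text{if }Q(\rho)=\infty,\ 0\leq\kappa<1,\\
(\log n)^{-1}&\text{if }Q(\rho)=\infty,\ \kappa=1,\\
1&\text{if }Q(\rho)=\infty,\ \kappa>1.
\end{cases}
\]
\end{enumerate}
\end{thm}

The extra assumptions in (ii) and (iii) hold, for instance, whenever the differences of the steps of $\Sc$ generate $\Zb^2$ and $\Sc$ lies in no closed half-plane bounded by a line through the origin. The first line of (iii), with two absorbing boundaries, contains the excursion asymptotics of \cite{DW} in the quadrant. For random walks we obtain the following.

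\begin{cor}\label{random}
Let $P$ be stochastic and $w$ centered. Assume that $\Sc$ generates $\Zb^2$ and that $P_0$ has period $p$. Put $\alpha=(\beta_1+\beta_2)/\xi$, and let $\tau$ be the return time to $o$. Along the multiples of $p$,
\[
\mathbb P(\tau=n)\sim Cn^{-1-|\alpha|/2}\quad(\alpha\neq0),\qquad \mathbb P(\tau=n)\sim\frac{C}{n(\log n)^2}\quad(\alpha=0).
\]
The walk is recurrent if and only if $\alpha\geq0$, and positive recurrent if and only if $\alpha>2$.
\end{cor}

Section \ref{comp} proves (i) and (ii). As in the compensation approach, we solve each boundary separately and then correct the error made on the other one. The corrections are operators, summed by Fredholm theory as in scattering problems. The key point is that long journeys from one axis to the other are always exponentially costly at $z=\rho$. Section \ref{asym} proves (iii). It follows the general plan of \cite{DW}, namely a harmonic function, a conditioned limit theorem and time reversal, and it uses test functions that go back to \cite{VW,AIM}. Section \ref{disc} treats the second question and gives examples. Some technical proofs are collected in Appendix \ref{app}.

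\section{The compensation approach}\label{comp}

Multiplying all weights by $\rho$, we assume from now on that $\rho=1$. Let $f_n$ be the weight of the loops of length $n$ at $o$ with no intermediate visit to $o$. Then
\[
F(z)=\sum_{n\geq1}f_nz^n=1-1/Q(z),\qquad F(1)\leq1 .
\]
After doubling $L$, the transposed kernel $P^*(x,y)=P(y,x)$ is a model of the same kind. A function $h$ is superharmonic for $P$ if $Ph\leq h$. An irreducible kernel has a positive superharmonic function if and only if its radius is at least $1$ \cite[Chapter 6]{Se}. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Walks in half-planes}

Let $D=\{\theta:\chi(\theta)\leq1\}$, with interior $D^\circ$ and projections $J_1,J_2$ on the axes. Since $\chi$ is strictly convex, $D^\circ=\{\chi<1\}$, and $D$ has at most one point if $\rho_0\leq1$. By irreducibility of $P_1$ and $P_2$, the set $\Sc$ has steps going up, down, left and right. Hence $J_1,J_2$ are closed. If $|z|\chi(\theta)<1$, then
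\begin{equation}\label{free}
\sum_n|z|^nP_0^n(x,y)\leq\frac{e^{\theta\cdot(x-y)}}{1-|z|\chi(\theta)} .
\end{equation}

Let $H_1=\Zb\times\{0,\dots,L-1\}$. Define an $L\times L$ matrix $M_1(\zeta,z)$ as follows. Its $(j,j')$ entry sums, over the $P_1$-paths from $(0,j)$ to some $(k,j')$ with no intermediate point in $H_1$, the weight of the path times $\zeta^kz^{\rm length}$.

For $a\in J_1$ the matrix $M_1(e^a,1)$ is finite, because $e^{\theta\cdot x}$ is $P_0$-superharmonic for $\theta\in D$. It is irreducible, and continuous in $a$ by dominated convergence. Let $\lambda_1(a)$ be its Perron root. If $a$ is interior to $J_1$, then \eqref{free} shows that $M_1$ is holomorphic near $\{|\zeta|=e^a,\,|z|\leq1\}$.

The function $\log\lambda_1$ is the cumulant generating function of a Markov additive process, so it is convex. The kernel $P_1$ joins each site to its translates in both directions. Therefore $(\log\lambda_1)''>0$ in the interior of $J_1$, and $\lambda_1(a)>1$ for large $|a|$. Put
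\[
I_1=\{a\in J_1:\lambda_1(a)\leq1\},
\]
and define $H_2,M_2,\lambda_2,I_2$ symmetrically.

\begin{lem}\label{half}
Let $i\in\{1,2\}$.
\begin{enumerate}[label={\rm(\alph*)}]
\item We have $1\leq\rho_i\leq\rho_0$. The set $I_i$ is a nonempty compact interval, and it is a single point if and only if $\rho_i=1$. For $P^*$ the corresponding interval is $-I_i$.
\item If $\rho_0>1$ and $I_i=\{a\}$, then $a$ is interior to $J_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $i=1$. We first check that $a\in I_1$ if and only if $P_1$ has a positive superharmonic function of the form $e^{ax_1}\varphi(x_2)$.

Suppose $\varphi$ exists. Consider the vertical walk with weights $w(s)e^{as_1}$, kept above height $L$. Its loops grow at exponential rate at most $1$. By cyclic shifts this rate is $\min\chi(a,\cdot)$, so $a\in J_1$. Also $M_1(e^a,1)\varphi\leq\varphi$ on $\{0,\dots,L-1\}$, so $a\in I_1$. Conversely, if $a\in I_1$, extend a Perron vector by the first-passage weights to $H_1$. Since a kernel and its transpose have the same radius, this criterion also gives the claim on $P^*$.

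A loop of $P_1$ shifted far to the right is a loop of $P$. Moreover $P^n(x,x)\leq1$ for all $x$, by supermultiplicativity. So $\rho_1\geq1$.

The positive superharmonic functions of $\rho_1P_1$ equal to $1$ at $o$ form a convex set, compact for pointwise convergence. The normalized horizontal shift acts continuously on it, and has a fixed point by the Schauder--Tychonoff theorem. The criterion, applied to $\rho_1P_1$, gives $\theta=(a,\theta_2)$ with $\chi(\theta)\leq1/\rho_1$ and $\lambda_1(a)\leq1/\rho_1$. Thus $\rho_1\leq\rho_0$ and $a\in I_1$. If $\rho_1>1$, then $I_1$ contains a neighborhood of $a$.

Conversely, an interior point $a$ of $I_1$ has $\lambda_1(a)<1$. The Perron root of $M_1(e^a,z)$ then stays below $1$ for some $z>1$, so $\rho_1>1$. Part (b) is proved in Appendix \ref{app}.
\end{proof}

\subsection{Crossing from one boundary to the other}

\begin{lem}\label{leg}
Suppose that $a=\min I_1$ is interior to $J_1$. There is a finite set $E$ with the following property. For all large $n$ and all $j<L$, consider the paths from $(n,j)$ to $o$ that visit $o$ only at their end and meet $\{x_1<L\}$ only inside $E$. Their total weight is at least $ce^{an}$.
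\end{lem}

\begin{proof}
Here $\lambda_1(a)=1$ and $\lambda_1'(a)\leq0$. Fix $\varepsilon>0$ and $\theta_2$ such that $(a-2\varepsilon,\theta_2)$ and $(a,\theta_2)$ lie in $D$. Then $\lambda_1(a-\varepsilon)>1$. Let $\varphi,\varphi_\varepsilon$ be right Perron vectors at $a$ and $a-\varepsilon$.

Multiply the weight of each $P_1$-path between points $x,y\in H_1$ by $e^{a(y_1-x_1)}\varphi(y_2)/\varphi(x_2)$. The successive visits to $H_1$ then form a Markov chain $(N_k,Y_k)$. The increments of $N_k$ have stationary mean $\lambda_1'(a)\leq0$ and are nondegenerate, so $\liminf N_k=-\infty$. Kill the chain when the underlying path enters $\{x_1<L\}$, and put
\[
G(n,j)=1+e^{-\varepsilon n}\varphi_\varepsilon(j)/\varphi(j).
\]
Without killing, one step raises the mean of $G$ by $(\lambda_1(a-\varepsilon)-1)(G-1)\geq ce^{-\varepsilon n}$. Killing lowers it by at most $Ce^{-2\varepsilon n}$. To see this, cut the path where it enters $\{x_1<L\}$. Bound the first part with the superharmonic function $e^{(a-2\varepsilon)x_1+\theta_2x_2}$, and the second part with $a$ or $a-\varepsilon$ in place of $a-2\varepsilon$.

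So there is $n_0$ such that $G$ is subharmonic for the killed chain on $n>n_0$. As $G$ is bounded on $n\geq L$, the chain reaches $L\leq n\leq n_0$ alive with probability at least $c$. It remains to undo the change of weights and to append a shortest path to $o$.
\end{proof}

The lemma also applies to the vertical boundary and to $P^*$. For $P^*$ it bounds the weight of paths from $o$ to $(n,j)$ from below by $ce^{-n\max I_1}$.

\begin{prop}\label{tilts}
Let $\rho_0>1$. There are $(a,b)\in I_1\times I_2$ and $\theta,\theta'\in D^\circ$ such that
\begin{equation}\label{cross}
\theta_1<a<\theta_1',\qquad\theta_2'<b<\theta_2 .
\end{equation}
We may take $a$ interior to $I_1$ unless $I_1$ is a point, and likewise for $b$.
\end{prop}

\begin{proof}
Let $\Omega^+$ be the set of $(a,b)$ for which a point $\theta$ as in \eqref{cross} exists, and $\Omega^-$ the set for which $\theta'$ exists. Both are open. We claim that
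\begin{equation}\label{corner}
(\max I_1,\min I_2)\in\Omega^+ .
\end{equation}
Call this point $(a,b)$ and suppose that \eqref{corner} fails. By Lemma \ref{half}(b), $a>\inf J_1$ and $b<\sup J_2$. So $D^\circ$ has points to the left of $a$, all of height at most $b$. It also has points above $b$, all to the right of $a$. Hence $a$ and $b$ are interior to $J_1$ and $J_2$. The highest point $\theta=(a,\theta_2)$ of $D$ above $a$ satisfies $\theta_2\leq b$. The upper boundary of $D$ is concave and rises to the right of $\theta$, so
\[
\chi(\theta)=1,\qquad\partial_1\chi(\theta)<0<\partial_2\chi(\theta).
\]
Choose $j<L$ from which some step leaves $H_1$. For large $n$ we build loops in three parts.
\begin{itemize}
\item Go from $o$ to $(n,j)$ as in Lemma \ref{leg} for $P^*$. This has weight at least $ce^{-an}$.
\item Leave $H_1$, and then draw steps from the probability $w(s)e^{\theta\cdot s}$. By the law of large numbers, with probability at least $c$ the walk never returns to $H_1$ and enters $\{x_1<L\}$ at some height $k\geq cn$. Stop there. Such a path has weight at least $ce^{an-\theta_2k}$ times its probability.
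\item Return to $o$ as in Lemma \ref{leg} for the vertical boundary. This has weight at least $ce^{bk}$.
\end{itemize}
Since $b\geq\theta_2$, these loops have total weight at least $c$. A loop determines its three parts, and hence $n$. Indeed, the second part ends at the first visit to $\{x_1<L\}$ outside $E$, and it starts at the last earlier visit to $H_1$. Summing over $n$ gives $F(1)=\infty$, a contradiction. This proves \eqref{corner}. By symmetry, $(\min I_1,\max I_2)\in\Omega^-$.

If these two points coincide, we are done. Otherwise let $(a,b)$ lie strictly between them on the segment joining them. Then $a$ is interior to $J_1$, by Lemma \ref{half}(b). If $(a,b)$ were outside $\Omega^+\cup\Omega^-$, the connected open set $D^\circ$ would lie in one open quadrant with vertex $(a,b)$, which is impossible. So $\Omega^+$ and $\Omega^-$ cover the segment. By connectedness they overlap on an open part of it.
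\end{proof}

\subsection{Compensating the errors}

\begin{prop}\label{mero}
In case {\rm(i)}, $Q$ continues meromorphically to a neighborhood of $z=1$. In case {\rm(ii)}, it is a meromorphic function of $\sqrt{1-z}$ near $z=1$, and a meromorphic function of $z$ near each point with $|z|=1$ and $z^p\neq1$.
\end{prop}

\begin{proof}
Split $A=\{x\in\Zb_+^2:\min(x_1,x_2)<L\}$ into the square $A_0=\{x_1,x_2<L\}$ and the two half-strips $A_1\subset H_1$, $A_2\subset H_2$. For $x,y\in A$, let $\mathcal K(z)(x,y)$ be the generating function of the paths from $x$ to $y$ with no intermediate point in $A$. For small $z$, $Q(z)$ is the $(o,o)$ entry of $(I-\mathcal K(z))^{-1}$.

Embed $A$ in the disjoint union $A'=A_0\sqcup H_1\sqcup H_2$. Let $\mathcal T(z)$ be the block diagonal kernel on $A'$ that vanishes on $A_0$ and acts on $H_i$ as the convolution with symbol $M_i$. It describes the two half-plane problems. Extend $\mathcal K$ to $A'$ by letting it equal $\mathcal T$ on each block $(H_i\setminus A_i)^2$, and $0$ at all other new entries. This does not affect $Q$.

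Take $a,b,\theta,\theta'$ from Proposition \ref{tilts}. Put $W(x)=e^{ax_1}$ on $H_1$, $W(x)=e^{bx_2}$ on $H_2$ and $W=1$ on $A_0$. Multiply the $(x,y)$ entry of both kernels by $W(y)/W(x)$. We claim that, for small $\varepsilon>0$, the error $\mathcal E=\mathcal K-\mathcal T$ satisfies
\begin{equation}\label{error}
|\mathcal E(z)(x,y)|\leq Ce^{-2\varepsilon(|x|+|y|)},\qquad|z|\leq1+\varepsilon .
\end{equation}
In all the paths involved, every step but the first is free, so we can use \eqref{free} and \eqref{cross}.
\begin{itemize}
\item Use $\theta$ for the entries from $A_1$ to $A_0$, $A_2$ or $H_1\setminus A_1$, and from $A_0$ or $H_2\setminus A_2$ to $A_2$. For example, from $A_1$ to $A_2$ the bound is $Ce^{-(a-\theta_1)x_1-(\theta_2-b)y_2}$.
\item Use $\theta'$ for the entries in the opposite directions.
\item On $A_1\times A_1$, the kernel $-\mathcal E$ counts the $P_1$-paths that enter $\{x_1<L\}$. Cut at the first entrance, at height $k$, and use $\theta$ before it and $\theta'$ after it. The bound is $Ce^{-(a-\theta_1)x_1-(\theta_1'-a)y_1}\sum_ke^{-(\theta_2-\theta_2')k}$. The block $A_2\times A_2$ is symmetric.
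\end{itemize}
This proves \eqref{error}.

Let $U$ be the multiplication by $e^{-\varepsilon|x|}$ on $\ell^2(A')$. Then $\widetilde{\mathcal E}=U^{-1}\mathcal EU^{-1}$ is Hilbert--Schmidt and holomorphic in $|z|<1+\varepsilon$. With $\Gamma=U(I-\mathcal T)^{-1}U$, the resolvent identity gives, for small $z$,
\begin{equation}\label{resolvent}
U(I-\mathcal K)^{-1}U=(I-\Gamma\widetilde{\mathcal E})^{-1}\Gamma .
\end{equation}
Expanding the right-hand side gives the successive compensation terms.

We now continue $\Gamma$. On $H_1$, the entries of $(I-\mathcal T)^{-1}$ at displacement $k$ are
\begin{equation}\label{fourier}
\frac1{2\pi i}\oint_{|\zeta|=1}\big(I-M_1(e^a\zeta,z)\big)^{-1}\zeta^{-k-1}\,d\zeta .
\end{equation}
The inverse exists for $|z|<1$, because $\lambda_1(a)\leq1$. If $\rho_1>1$, then $\lambda_1(a)<1$, and it exists in a larger disc.

If $\rho_1=1$, then $\lambda_1(a)=1$, $\lambda_1'(a)=0$ and $\lambda_1''(a)>0$. By Wielandt's theorem \cite{Se}, the matrix can be singular at $|\zeta|=|z|=1$ only if $\zeta^kz^n=1$ for every path of length $n$ from a site of $H_1$ to its translate by $k$. This forces $z^p=1$, and for $z=1$ it forces $\zeta=1$. Near $(\zeta,z)=(1,1)$, the determinant has two zeros $\zeta_\pm=1\pm ct+O(t^2)$. By Weierstrass preparation, they are holomorphic in $t=\sqrt{1-z}$.

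In \eqref{fourier}, move the contour slightly outward past $\zeta_+$ if $k\geq0$, and slightly inward past $\zeta_-$ if $k<0$. We obtain an exponentially decaying kernel, holomorphic in $z$, plus the residues. These are multiples of $\zeta_\pm^{-k}$, with a simple pole at $t=0$. For small $t$, the factors $U$ absorb the growth of $\zeta_\pm^{-k}$. So this block of $\Gamma$ is meromorphic in $t$ near $0$, with a residue of finite rank. The block $H_2$ is treated in the same way.

The operator $I-\Gamma\widetilde{\mathcal E}$ is invertible near $z=0$, hence outside a discrete subset of the unit disc. By the meromorphic Fredholm theorem \cite[Theorem XIII.13]{RS}, its inverse is meromorphic on each of the neighborhoods just considered. The $(o,o)$ entry of \eqref{resolvent} is $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts {\rm(i)} and {\rm(ii)}]
The function $F=1-1/Q$ is bounded in the unit disc. So it is holomorphic at every point of the circle where $Q$ is meromorphic, in $z$ or in $\sqrt{1-z}$.

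In case (i), $z=1$ is a singularity of $Q$ by Pringsheim's theorem, hence a pole. Thus $F(1)=1$ and $F'(1)<\infty$, and the renewal theorem applies.

In case (ii), say $I_1=\{a\}$. By Lemmas \ref{half}(b) and \ref{leg}, applied to $P$ and to $P^*$, the first-return loops with a marked visit to $(n,0)$ have weight at least $ce^{-an}e^{an}$. Summing over $n$ gives $F'(1)=\infty$. Therefore
\[
F(z)=F(1)-c\sqrt{1-z}+O(1-z),\qquad c>0 .
\]
Also $F(z)\neq1$ when $|z|\leq1$ and $z^p\neq1$, and $F$ is a function of $z^p$. Singularity analysis \cite{FS} applied to $Q=1/(1-F)$ gives the result.
\end{proof}

\section{Asymptotic analysis in the critical case}\label{asym}

We now assume the hypotheses of (iii), with the normalization of the introduction. Then $P_0$ is irreducible, $D=\{0\}$ and $I_1=I_2=\{0\}$. The Perron root of $M=M_1(1,1)$ is at most $1$, with equality exactly when the horizontal boundary is reflecting. Every statement below also holds for $P^*$, and we mark the corresponding objects with a star.

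\subsection{Boundary layers}

Fix a small $\gamma>0$ and put $e(j)=e^{-\gamma j}$.

\begin{lem}\label{layer}
There is a positive function $h=1+O(e)$ on $\Zb_+$ with the following properties. Put $g(j)=\sum_sP_1((0,j),(0,j)+s)\,h(j+s_2)\,s$, so that $g=O(e)$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If the boundary is absorbing, then $ce\leq h-Th\leq Ce$.
\item If it is reflecting, then $Th=h$. There is $\psi:\Zb_+\to\Rb^2$ with $\psi=O(e)$ and $g+(T-I)\psi=ev$, where $v$ is a positive multiple of $m$. Moreover $m_2=\Sigma_{22}/2$ and $\beta_1^*=-\beta_1$.
\end{enumerate}
\end{lem}

\begin{proof}
On $j\geq L$, the kernel $T$ is a centered walk whose jumps generate $\Zb$. So $\zeta=1$ is the only root of $\sum_sw(s)\zeta^{s_2}=1$ on the unit circle. Take $\gamma$ so small that there is no root in $e^{-\gamma}\leq|\zeta|<1$. This has two consequences.
\begin{itemize}
\item For each $k=O(e)$ there is $\psi_0=O(e)$ with $(T-I)\psi_0=k$ on $j\geq L$. It is obtained by inverting the convolution on the circle $|\zeta|=e^{-\gamma}$.
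\item Each $\varphi$ on $\{0,\dots,L-1\}$ has a unique bounded extension $\bar\varphi$ that is harmonic on $j\geq L$. Its values are averages of those of $\varphi$, it equals a constant plus $O(e)$, and $(T-I)\bar\varphi=(M-I)\varphi$ on $j<L$.
\end{itemize}
In case (a), take $\varphi=(I-M)^{-1}\mathbf1$ and $k=-e$. A multiple of $\bar\varphi+\varepsilon\psi_0$ works for small $\varepsilon$.

In case (b), take $h=\bar\varphi$ for a suitably scaled Perron vector $\varphi$, and obtain $h^*$ in the same way from $P^*$. The range of $M-I$ has codimension one. So the functions $k=O(e)$ for which $(T-I)\psi=k$ has a solution $\psi=\text{const}+O(e)$ form a subspace of codimension at most one. Subtracting a multiple of $h$, we may take $\psi=O(e)$, and then $\sum_jh^*(j)k(j)=0$. This condition therefore characterizes the subspace. The existence of $\psi$ follows, with $v=m/\sum_jh^*(j)e(j)$.

Next, $g_2=(T-I)(jh)$. Sum this against $h^*$ over $j\leq N$ and use $h^*T=h^*$. Only the jumps across level $N$ remain. Up to an exponentially small error, they contribute
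\[
\sum_sw(s)\Big(Ns_2+\frac{s_2(s_2+1)}2\Big)=\frac{\Sigma_{22}}2 .
\]
Finally, truncate the sums defining $m_1$ and $m_1^*$ at level $N$ and add them. Again only the jumps across level $N$ remain, and we get $m_1+m_1^*=\sum_sw(s)s_1s_2=\Sigma_{12}$. By \eqref{angle}, $\beta_1^*=-\beta_1$.
\end{proof}

Write $h_1,\psi_1,e_1,v_1$ for these objects, viewed as functions of $x_2$. Write $h_2,\psi_2,e_2,v_2$ for those of the vertical boundary, viewed as functions of $x_1$. On an absorbing boundary put $\psi_i=0$.

The map $\Sigma^{-1/2}$ sends the quadrant to a wedge of angle $\xi$. Let $(r,\vartheta)$ be polar coordinates in that wedge, with the horizontal axis at $\vartheta=0$, and let $\Delta=\sum\Sigma_{kl}\partial_k\partial_l$ be its Laplacian. By \eqref{angle} and Lemma \ref{layer}, on a reflecting boundary $v_i$ makes the angle $\beta_i$ with the inward normal, counted positively toward the corner. On an absorbing boundary put $\beta_i=\beta_i^*=\pi/2$. Set
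\[
\alpha=(\beta_1+\beta_2)/\xi,\qquad a=\max(\alpha,0).
\]
Then \eqref{kappa} reads $\kappa=(a+a^*)/2$.

For a smooth function $f$ on the quadrant minus the origin, define
\[
\widetilde f=f+\sum_{i=1,2}\big[(h_i-1)f+\psi_i\cdot\nabla f\big].
\]

\begin{lem}\label{taylor}
Let $f$ be homogeneous of degree $d$, or the sum of such a function of degree $d=0$ and $\log r$. As $r\to\infty$,
\[
(P-I)\widetilde f=\tfrac12\Delta f+e_1b_1f+e_2b_2f+O\big(r^{d-3}+(e_1+e_2)r^{d-2}\big).
\]
Here $b_if=v_i\cdot\nabla f$ on a reflecting boundary. On an absorbing one, $b_if=-c_i(x)f+O(r^{d-1})$, with $c\leq c_i(x)\leq C$.
\end{lem}

\begin{proof}
By symmetry, take $x_1\geq x_2$. There $P=P_1$, and the terms with $i=2$ are exponentially small in $r$. Taylor's formula gives
\begin{align*}
P(h_1f)&=f\,Th_1+g\cdot\nabla f+\tfrac12\Delta f+O(r^{d-3}+e_1r^{d-2}),\\
P(\psi_1\cdot\nabla f)&=(T\psi_1)\cdot\nabla f+O(e_1r^{d-2}).
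\end{align*}
Now apply Lemma \ref{layer}.
\end{proof}

\subsection{The harmonic function}

Consider the harmonic functions $U=r^d\cos(d\vartheta-\beta)$. On reflecting boundaries, up to positive factors,
\begin{equation}\label{oblique}
v_1\cdot\nabla U=d\sin(\beta-\beta_1),\qquad v_2\cdot\nabla U=d\sin(d\xi-\beta-\beta_2).
\end{equation}
Define
\[
u=\begin{cases}r^\alpha\cos(\alpha\vartheta-\beta_1)&\text{if }\alpha>0,\\ \log r+\vartheta\tan\beta_1&\text{if }\alpha=0,\\ 1&\text{if }\alpha<0.\end{cases}
\]
Then $\Delta u=0$. Also $v_i\cdot\nabla u=0$ on reflecting boundaries and $u=0$ on absorbing ones. Note that $\alpha\leq0$ occurs only when both boundaries are reflecting. If $\alpha\neq0$, put $\bar u=u$ and $u_n=n^{a/2}$. If $\alpha=0$, put $\bar u=1$ and $u_n=\log\sqrt n$.

Far from the origin, neighboring sites are joined by paths of bounded length, because $P_0,P_1,P_2$ are irreducible. So after deleting a large square around $o$, exactly one infinite communicating class remains, and its complement $\Bc$ is finite. Let $\Ph$ be the restriction of $P$ to this class. It is irreducible, and it has period $p$ because $P_0$ does. We fix an integer $s>\max(a,a^*)/2$, and take the square large enough for all that follows, for both $P$ and $P^*$. Let $\Qc$ be the open quadrant.

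\begin{prop}\label{harm}
There is a function $H$ with $c\leq H\leq C$ and $\Ph H\leq H$. There is a positive function $V$ with $\Ph V=V$ and
\[
V=\widetilde u+o(r^a)\quad(\alpha\neq0),\qquad V=\widetilde u+O(1)\quad(\alpha=0).
\]
In particular, $V(y\sqrt n)/u_n\to\bar u(y)$ locally uniformly in $\Qc$, and $V(y\sqrt n)/u_n\leq C(1+|y|^2)^s$.
\end{prop}

\begin{proof}
Call a homogeneous function $f$ \emph{strict} if $\Delta f<0$ and $v_i\cdot\nabla f<0$ on the reflecting boundaries. We build strict functions from \eqref{oblique}, always with $U>0$ on the closed wedge minus the corner. Let $d<0$ and $\eta>0$ be close to $0$.
\begin{itemize}
\item If $\alpha<0$, take $\beta_1<\beta<d\xi-\beta_2$. Then $B_0=U^{1/2}$ is strict.
\item If $\alpha\geq0$, take $d\xi-\beta_2<\beta<\beta_1$, with $\beta$ bounded away from $\pm\pi/2$ as $d\to0$. Then $B_0=-U^2$ is strict.
\item If $\alpha>0$, take instead the function $U$ of degree $\alpha-2\eta/\xi$ with $\beta=\beta_1-\eta$. Then $B_1=U^{1-\eta}$ is strict, of degree slightly below $a$.
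\end{itemize}
Put $\iota_i=1$ if boundary $i$ is absorbing, and $\iota_i=0$ otherwise. Let $f$ be a positive strict function of degree $d'$, or let $f=1+B_0$ with $B_0$ of degree $d'$. For large $r$, Lemma \ref{taylor} gives
\begin{equation}\label{barrier}
(I-P)\widetilde f\geq c\Big(r^{d'-2}+\sum_ie_ir^{d'-1+\iota_i}\Big).
\end{equation}
Indeed, the boundary inequalities hold in small sectors around the axes, and $e_i$ is exponentially small outside them. So we may take $H=\widetilde f$ with $f=1+B_0$.

Let $B=B_1$, $1+B_0$ or $B_0$ according as $\alpha>0$, $\alpha=0$ or $\alpha<0$. It satisfies \eqref{barrier} with $a-\frac12<d'<a$. Let $\delta_i$ be the distance to boundary $i$. The boundary conditions on $u$ and Lemma \ref{taylor} give
\[
|(P-I)\widetilde u|\leq C\Big(r^{a-3}+\sum_i(1+\delta_i)e_ir^{a-2+\iota_i}\Big).
\]
Treating $\delta_i\leq\sqrt r$ and $\delta_i>\sqrt r$ separately, we see that this is at most $C(I-P)\widetilde B$. Deleting $\Bc$ affects finitely many sites, and it can only increase $(I-P)\widetilde B$. So $|(\Ph-I)\widetilde u|\leq C(I-\Ph)\widetilde B$ everywhere outside $\Bc$.

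For large $C$, the function $\widetilde u+C\widetilde B$ is thus nonnegative and superharmonic, while $\widetilde u-C\widetilde B$ is subharmonic. The decreasing limit $V=\lim_n\Ph^n(\widetilde u+C\widetilde B)$ is harmonic and lies between them. It is nonzero, hence positive by irreducibility.
\end{proof}

Let $Z$ be Brownian motion in the quadrant with covariance $\Sigma$. It is reflected in direction $v_i$ on the reflecting boundaries, and killed at the absorbing boundaries and at the corner. Let $\Pi_t$ be its transition kernel. Varadhan and Williams \cite{VW} proved that $Z$ does not reach the corner when $\alpha\leq0$. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{three}
The following hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item For $k=0,\dots,s+1$, we have $\sum_y\Ph^n(x,y)(n+|y|^2)^k\leq C(n+|x|^2)^k$.
\item We have $\Ph^n(x,y)\leq C/n$ for all $x,y$ and $n\geq1$.
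\item Suppose that $y_n/\sqrt n\to y\in\Qc$ and $k_n/n\to t>0$, and that $\phi$ is continuous with compact support in $\Qc$. Then $\sum_{y'}\Ph^{k_n}(y_n,y')\phi(y'/\sqrt n)\to\Pi_t\phi(y)$.
\end{enumerate}
\end{lem}

\subsection{Convergence of the rescaled walk}

Fix $x\notin\Bc$ and put
\[
\mu_n=u_n\sum_y\Ph^n(x,y)\,\delta_{y/\sqrt n}.
\]

\begin{prop}\label{weak}
There is a nonzero finite measure $\mu$ on $\Qc$, independent of $x$, such that $\mu_n\to V(x)\mu$ weakly. It dominates a measure with a positive continuous density on $\Qc$.
\end{prop}

\begin{proof}
We first prove tightness. Let $\Phi(y)=(1+|y|^2)^s$, and for large $A$ put $k=\lfloor n/A\rfloor$. We claim that there is a compact set $K=K(A)\subset\Qc$ such that, for large $n$ and all $y$,
\begin{equation}\label{outside}
\sum_{y'\notin\sqrt nK}\Ph^{n-k}(y,y')\,\Phi(y'/\sqrt n)\leq CA^{-s}\,\Phi(y/\sqrt k),
\end{equation}
with $C$ independent of $A$.

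If $|y|\geq\sqrt n$, Lemma \ref{three}(a) bounds the whole sum by $C(|y|^2/n)^s$, which is enough. If $|y|\leq\sqrt n$, the terms with $|y'|>R\sqrt n$ contribute at most $CR^{-2}$, by Lemma \ref{three}(a) with exponent $s+1$. The remaining terms within distance $\delta\sqrt n$ of the axes contribute at most $C_R\,\delta+o(1)$, by Lemma \ref{three}(b). Choosing $R$ and then $\delta$ makes the sum smaller than $A^{-s}$. This proves \eqref{outside}.

Since $u_n/u_k\leq2A^{a/2}$ for large $n$, we obtain
\begin{equation}\label{rec}
\int_{K^c}\Phi\,d\mu_n\leq CA^{a/2-s}\int\Phi\,d\mu_k .
\end{equation}
On the other hand, $V(x)=\sum_y\Ph^n(x,y)V(y)$, and $V\geq c_Ku_n$ on $\sqrt nK$ for large $n$. So $\int_K\Phi\,d\mu_n$ is bounded.

Choose $A$ with $CA^{a/2-s}\leq1/2$. Then $\int\Phi\,d\mu_n\leq\frac12\int\Phi\,d\mu_k+C$, so these integrals are bounded. Letting $A\to\infty$ in \eqref{rec} shows that $\Phi\mu_n$ is asymptotically tight in $\Qc$. By Proposition \ref{harm}, every limit point $\nu$ of $(\mu_n)$ satisfies $\int\bar u\,d\nu=V(x)$.

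We now prove that the limit is unique. Take two starting points $x$, and let $\mathcal L$ be the set of all the probability measures $\bar u\nu/V(x)$ that they produce. It is tight in $\Qc$. Define a kernel $\Lambda$ on $\Qc$ by
\[
\Lambda\phi(y)=\frac1{\bar u(y)}\int\Pi_1(y,dy')\,\bar u(y')\,\phi(y'/\sqrt2).
\]
It is sub-Markov, by $\Ph V=V$, Lemma \ref{three}(c) and Fatou's lemma. Cut the paths of length $n$ at time $\lfloor n/2\rfloor$, pass to a subsequence, and use Lemma \ref{three}(c) with tightness. This shows that every element of $\mathcal L$ has the form $\sigma\Lambda$ with $\sigma\in\mathcal L$.

Suppose that the diameter $\delta$ of $\mathcal L$ in total variation is positive. Choose a compact set $K\subset\Qc$ with $\sigma(K^c)\leq\delta/4$ for all $\sigma\in\mathcal L$. The kernel $\Pi_1$ dominates that of Brownian motion killed on both axes, whose density is positive and continuous. So $\Lambda(y,\cdot)\geq c\sigma_0$ for all $y\in K$, for some probability $\sigma_0$.

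If $\sigma,\sigma'\in\mathcal L$ are at distance at least $\delta/2$, both parts $(\sigma-\sigma')^\pm$ give $K$ a mass at least $\delta/4$. Applying $\Lambda$ then lowers their distance by at least $c\delta/4$. Closer pairs stay within $\delta/2$. So $\mathcal L$ has diameter less than $\delta$, a contradiction.

Hence $\mathcal L=\{\bar u\mu\}$ for a single measure $\mu$. The last assertion follows from $\bar u\mu=(\bar u\mu)\Lambda$.
\end{proof}

Call $n$ \emph{admissible} for $(x,y)$ if it is congruent modulo $p$ to the lengths of the paths from $x$ to $y$. Put
\[
\omega_n=\frac1{nu_nu_n^*}.
\]
Thus $\omega_n=n^{-1-\kappa}$ if $\kappa>0$, and $\omega_n=4/(n\log^2n)$ if $\kappa=0$.

\begin{prop}\label{local}
There is $C>0$ such that, for all $x,x'\notin\Bc$ and along admissible $n$,
\[
\Ph^n(x,x')\sim CV(x)V^*(x')\,\omega_n .
\]
\end{prop}

\begin{proof}
The measures $\mu_n$ have bounded mass. With Lemma \ref{three}(b), this gives
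\begin{equation}\label{sup}
\sup_y\Ph^n(x,y)\leq C_x/(nu_n).
\end{equation}
Let $K\subset\Qc$ be compact, let $y\in\sqrt nK$, and let $k=\lfloor\varepsilon n\rfloor$. Read the last $k$ steps of a path backward from $y$. The kernels $\Ph^k(\cdot,y)$ and $P_0^k(\cdot,y)$ differ only through the paths that reach the boundary strips. The free walk does so with probability at most $Ce^{-c/\varepsilon}$. The continuations of such a path have bounded total weight, thanks to $H^*$. By \eqref{sup},
\[
nu_n\Big|\Ph^n(x,y)-\sum_{y'}\Ph^{n-k}(x,y')P_0^k(y',y)\Big|\leq Ce^{-c/\varepsilon}.
\]
Since $P_0$ has period $p$, the cyclic classes of $P$ and $P_0$ agree away from the axes. Apply the local limit theorem to $P_0^k$, together with Proposition \ref{weak}. Uniformly in $y\in\sqrt nK$ with $n$ admissible,
\[
nu_n\Ph^n(x,y)=pV(x)\,\varrho_\varepsilon(y/\sqrt n)+O(e^{-c/\varepsilon})+o(1).
\]
Here $\varrho_\varepsilon$ is $(1-\varepsilon)^{-a/2}$ times the convolution of the Gaussian density of covariance $\varepsilon\Sigma$ with $\mu$ dilated by $\sqrt{1-\varepsilon}$.

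The left-hand side does not depend on $\varepsilon$. So $\varrho_\varepsilon$ converges locally uniformly, as $\varepsilon\to0$, to a continuous function $\varrho$. This function is the density of $\mu$, so it is positive. We have shown that
\[
nu_n\Ph^n(x,y)=pV(x)\varrho(y/\sqrt n)+o(1).
\]
Finally, write
\[
\Ph^n(x,x')=\sum_y\Ph^{\lceil n/2\rceil}(x,y)\,(\Ph^*)^{\lfloor n/2\rfloor}(x',y).
\]
On $\sqrt nK$, use the last estimate for the first factor and Proposition \ref{weak} for the second. Outside $\sqrt nK$, use \eqref{sup} and the tightness of $\mu_n^*$. The result follows, with $C=2^{1+\kappa}p\int\varrho\,d\mu^*$.
\end{proof}

\subsection{Asymptotic results}

\begin{proof}[Proof of Theorem \ref{main}, part {\rm(iii)}]
Let $\mathcal A$ be the class of nonnegative sequences that are supported on one residue class modulo $p$ and equal $(c+o(1))\omega_n$ on it, for some $c\geq0$. The sequence $\omega_n$ is regularly varying and summable. By \cite{CNW}, $\mathcal A$ is closed under convolution, and under sums of sequences on the same class. It is also closed under geometric series of sequences supported on $p\Zb$ with total mass less than $1$.

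By Proposition \ref{local}, the weights of the paths between two sites of $\Bc$, with no intermediate point in $\Bc$, form a sequence in $\mathcal A$. For at least one pair of sites, $c>0$.

Eliminate the sites of $\Bc\setminus\{o\}$ one at a time. The first-return loops at such a site have total weight at most $1$, and some of them pass through $o$. So every geometric series that arises has ratio less than $1$. By irreducibility, the positive constant survives, and we obtain
\begin{equation}\label{first}
f_n\sim c\,\omega_n\qquad(n\in p\Zb),\qquad c>0 .
\end{equation}
If $F(1)<1$, then $q_n\sim f_n/(1-F(1))^2$ by \cite{CNW}. If $F(1)=1$, divide all lengths by $p$ and put $r_n=\sum_{k>n}f_k$. The remaining cases follow from \eqref{first} and the renewal theorems for regularly varying $f_n$:
\begin{itemize}
\item if $\kappa>1$, the mean is finite and $q_n$ has a positive limit;
\item if $\kappa=1$, then $q_n\sim1/\sum_{k\leq n}r_k$ \cite{Er};
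\item if $0<\kappa<1$, then $q_n\sim\sin(\pi\kappa)/(\pi nr_n)$ \cite{Do};
\item if $\kappa=0$, then $q_n\sim f_n/r_n^2$ \cite{Na,AB}.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Corollary \ref{random}]
We have $1\leq\rho\leq\rho_0=1$ and $\theta^*=0$. Both boundaries are reflecting, since $T$ is stochastic and centered at infinity. So $\kappa=|\alpha|/2$, and the asymptotics are \eqref{first}. By Proposition \ref{weak}, the probability of avoiding $\Bc$ up to time $n$ is equivalent to $V(x)\mu(\Qc)/u_n$. It tends to $0$ exactly when $\alpha\geq0$. In that case $\tau$ has finite mean exactly when $\kappa>1$.
\end{proof}

\section{Discussion}\label{disc}

\subsection{Growth constants and holonomy}

\begin{cor}\label{nature}
If the weights are algebraic numbers, then $\rho$ is algebraic in cases {\rm(ii)} and {\rm(iii)}. Suppose now that the weights are integers and that {\rm(iii)} applies with $\kappa$ irrational. If $Q(\rho)<\infty$ or $\kappa<1$, then $Q$ is nonholonomic.
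\end{cor}

\begin{proof}
In both cases $\rho=\min(\rho_1,\rho_2)$. The entries of $M_i$ are first-passage series of a one-dimensional walk with bounded steps, so they are algebraic. The loop series of $P_i$ is the constant term in $\zeta$ of an entry of $(I-M_i)^{-1}$. It is therefore holonomic over $\overline{\mathbb Q}$ \cite{Li}, and its singularity $\rho_i$ is algebraic.

For the second claim, an integer sequence equivalent to $C\rho^{-n}n^{\nu}$ with $\nu$ irrational has a nonholonomic generating function \cite[Theorem 3]{BRS}. Apply this to $(q_{pn})$.
\end{proof}

\subsection{Three examples}

For the model of \cite{ALR}, one finds $\rho_0=1/2$ and $\rho_1=\rho_2=1/\sqrt8$, while $\rho\approx0.345$. It falls under case (i).

In case (i) the growth constant can be transcendental. Take the simple walk, with the steps that leave the quadrant forbidden, and add a loop of weight $4$ at the origin. Without the loop, the excursion series is
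\[
Q_0(z)=\frac{1-{}_2F_1(-\frac12,\frac12;2;16z^2)}{2z^2}.
\]
So $Q=Q_0/(1-4zQ_0)$, and $\rho$ is the root of $4zQ_0(z)=1$ in $(0,1/4)$. In terms of the complete elliptic integrals of modulus $k=4\rho$,
\[
{}_2F_1\big(-\tfrac12,\tfrac12;2;k^2\big)=\frac4{3\pi k^2}\big[(1+k^2)\mathbf E(k)-(1-k^2)\mathbf K(k)\big].
\]
If $\rho$ were algebraic, this number would be algebraic. But $\mathbf K(k)/\pi$ and $\mathbf E(k)/\pi$ are algebraically independent for algebraic $k\in(0,1)$, by a theorem of Chudnovsky \cite{Ch}. So $\rho$ is transcendental.

Finally, the boundary alone can create an irrational exponent. Take the simple walk in the interior, whose group is finite. Allow the steps $(\pm1,0)$, $(0,1)$, $(1,2)$ on the horizontal axis, their mirror images on the vertical axis, and $(1,0)$, $(0,1)$ at the origin. All weights are $1$. Then $P/4$ is substochastic and loses mass at $o$, so $\rho=\rho_0=1/4$ and $Q(\rho)<\infty$. Both boundaries are reflecting, $m$ is proportional to $(1,3)$, and $\tan\beta_1=\tan\beta_2=-1/3$. Hence
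\[
q_{2n}\sim C\,16^n\,n^{-1-\frac2\pi\arctan\frac13}.
\]
The exponent is irrational, because $(3+i)/(3-i)$ is not a root of unity. So $Q$ is nonholonomic.

\subsection{What remains open}

We have not decided whether the particular constant of \cite{ALR} is algebraic. We have treated excursions only, and not walks with a free endpoint. Cases (ii) and (iii) also leave out the models whose boundary rules break a periodicity of the homogeneous walks. For these we expect oscillating constants, and possibly other exponents when $\Sc$ generates a proper sublattice.

\appendix
\section{Remaining proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{half}{\rm(b)}]
Suppose that $I_1=\{a\}$ and that $a$ is, say, the right endpoint of $J_1$. There is $\theta=(a,\theta_2)$ with $\chi(\theta)=1$ and $\partial_2\chi(\theta)=0$. As $D^\circ\neq\emptyset$, we have $d=\partial_1\chi(\theta)>0$.

Draw steps from the probability $w(s)e^{\theta\cdot s}$, starting at a height at least $L$. The vertical motion is centered, so the hitting time $\sigma$ of $H_1$ is finite and has infinite mean. The horizontal displacement $Y$ at time $\sigma$ satisfies $\mathbb P(\sigma>n,\,Y<dn/2)\leq Ce^{-cn}$. Hence $\mathbb EY=+\infty$.

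So some entry of $M_1(e^{a'},1)$ has left derivative $+\infty$ at $a'=a$. By convexity, no entry has left derivative $-\infty$. The Perron root of an irreducible matrix has a positive derivative with respect to each entry. Thus $\lambda_1(a')<\lambda_1(a)\leq1$ for $a'$ slightly below $a$, contradicting $I_1=\{a\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{three}{\rm(a)}]
For $k=0$, use $H$. For $k\geq1$, choose $f=r^{2k}G(\vartheta)$ with $G>0$, with $G'(0)$ very negative and $G'(\xi)$ very positive. Then $v_i\cdot\nabla f<0$ on the reflecting boundaries. Outside $\Bc$ we have $\widetilde f\asymp r^{2k}$, and Lemma \ref{taylor} gives $(\Ph-I)\widetilde f\leq Cr^{2k-2}$. Summing over time, the claim follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{three}{\rm(b)}]
We use Nash's argument; see \cite[Section 14]{Wo}. Put $R(x,y)=\Ph(x,y)H(y)/H(x)$ and $\pi=HH^*$. Then $R\mathbf1\leq\mathbf1$, $\pi R\leq\pi$, and $c\leq\pi\leq C$. With norms taken with respect to $\pi$, it follows that $\|Rf\|_1\leq\|f\|_1$ and
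\begin{equation}\label{energy}
\|f\|_2^2-\|R^kf\|_2^2\geq\frac12\sum_{x,y,y'}\pi(x)R^k(x,y)R^k(x,y')\big(f(y)-f(y')\big)^2 .
\end{equation}
Fix a large $\ell$. Let $y,y'$ be in the same cyclic class, with $|y-y'|\leq\ell$. By irreducibility, they can be reached from a common site by two paths of the same length $k$. Up to translations there are only finitely many local configurations, and such paths can be extended backward. So $k$ can be chosen uniformly, and the weights of these paths are bounded below.

Each cyclic class, with these pairs as edges, is roughly isometric to $\Zb_+^2$. It therefore satisfies the two-dimensional Nash inequality. For $f$ supported on one class, the right-hand side of \eqref{energy} is thus at least $c\|f\|_2^4/\|f\|_1^2$. Iterating gives $\|R^n\delta_y\|_2^2\leq C/n$. The same holds for the adjoint of $R$, and the Cauchy--Schwarz inequality concludes the proof.
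\end{proof}

\begin{proof}[Proof of Lemma \ref{three}{\rm(c)}]
Consider first the half-plane walk $P_1$ at a reflecting boundary. Its transform by $h_1$ is a Markov chain $X$. By Lemma \ref{layer}(b),
\[
X_k+\frac{\psi_1}{h_1}(X_k)-v_1\ell_k,\qquad\text{where}\quad \ell_k=\sum_{j<k}\frac{e_1}{h_1}(X_j),
\]
is a martingale. Its increments are bounded, with conditional covariance $\Sigma+O(e_1(X_k))$.

Over $O(n)$ steps, $\ell$ increases by $o(1)$ in total while the height of $X$ exceeds $\log^2n$. The height is nonnegative, and $v_1$ points upward. So the vertical component of $v_1\ell$ is within $O(\log^2n)$ of the Skorokhod regulator of the vertical component of the martingale. In particular $\ell_n=O(\sqrt n)$ in probability, and the bracket of the martingale is $n\Sigma+o(n)$. The martingale central limit theorem and the continuity of the Skorokhod map now show that the rescaled chain converges to reflected Brownian motion in the half-plane.

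In the closed quadrant, define
\[
O=\{|y|<A,\ u(y)>\varepsilon\}\quad\text{if }\alpha>0,\qquad O=\{\varepsilon<|y|<A\}\quad\text{if }\alpha\leq0 .
\]
The closure of $O$ avoids the corner and the absorbing boundaries. Transform $P$ by the product of the $h_i$ over the reflecting boundaries. In $\sqrt nO$, up to exponentially small errors, the result is stochastic and agrees locally with one of the chains above or with $P_0$. Concatenate at the successive passages between neighborhoods of the two axes. For all but countably many $\varepsilon$ and $A$, we obtain convergence to $Z$ up to the exit from $O$. The transforming factor tends to $1$ at $y_n$ and on $\sqrt n\operatorname{supp}\phi$. So the paths that stay in $\sqrt nO$ contribute, in the limit,
\[
\mathbb E_y\big[\phi(Z_t);\ Z\text{ stays in }O\text{ up to time }t\big].
\]
This tends to $\Pi_t\phi(y)$ as $\varepsilon\to0$ and $A\to\infty$.

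It remains to bound the paths that leave $\sqrt nO$. After the exit, the total weight of the continuations is bounded, thanks to $H$. Exits through $|y|=A$ are therefore negligible as $A\to\infty$, because $Z$ does not explode. If $\alpha\leq0$, exits through $|y|=\varepsilon$ are negligible as $\varepsilon\to0$, because $Z$ does not reach the corner.

If $\alpha>0$, Proposition \ref{harm} gives $V\leq(C\varepsilon+o(1))n^{a/2}$ at an exit through $u=\varepsilon$, while $V\geq cn^{a/2}$ on $\sqrt n\operatorname{supp}\phi$. Since $V$ is harmonic, these paths contribute at most $C\varepsilon+o(1)$.
\end{proof}

\end{document}
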